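\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gbf}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\cotimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\GL}{GL}
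\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{$S$-arithmetic (co)homology and non-cohomological automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $S$-arithmetic homology of a reductive group over a number field with coefficients in $W\otimes\pi$ is finite-dimensional, and is computed by automorphic forms, for every Casselman--Wallach representation $W$ at infinity and every finitely generated smooth representation $\pi$ at $S$. We describe both its cuspidal and its Eisenstein summand. This extends a theorem of Tarrach, in which $W$ is finite-dimensional, $\pi$ is induced from a supercuspidal representation, and only the cuspidal summand is described. The main tool is a surjectivity criterion which strengthens the Casselman--Wallach theorem. As an application, we show that the homology of $\GL_3(\Z)$ with principal series coefficients detects the zeros of the Riemann zeta function.
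\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gbf$ be a connected reductive group over a number field $F$ and let $S$ be a finite, possibly empty, set of finite places. Put $G=\Gbf(F\otimes_\Q\R)$ and $G_S=\prod_{v\in S}\Gbf(F_v)$. An $S$-arithmetic subgroup of $\Gbf(F)$ is discrete in $G\times G_S$, and any representation of this product can serve as coefficients for its homology. Tarrach \cite{Tar} showed that infinite-dimensional representations of $G_S$ still give finite-dimensional homology in many cases, and that they select automorphic representations with prescribed behaviour at $S$. His coefficients at infinity are finite-dimensional, so only cohomological automorphic representations are seen.

In this article we allow infinite-dimensional coefficients at all places of $S\cup\{\infty\}$ at once. The resulting homology sees every automorphic form, Maass forms included, and we show that it remains finite-dimensional.

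\subsection{Automorphic forms and the cohomology of Casselman--Wallach representations}

Fix a compact open subgroup $K^S\subseteq\Gbf(\A_F^{S,\infty})$. For a representation $V$ of $G\times G_S$, the $S$-arithmetic homology of \cite{Tar} is
\[
 H_*(K^S,V)=H_*\bigl(\Gbf(F),\C[\Gbf(\A_F^{S,\infty})/K^S]\otimes V\bigr).
\]
It is a finite sum of homology groups of $S$-arithmetic groups, in the abstract sense: no completion or Hausdorff quotient is taken. Cohomology is defined in the same way, with the $V$-valued functions on $\Gbf(\A_F^{S,\infty})/K^S$.

Theorem 1.1 of \cite{Tar} concerns $V=W\otimes\pi$, where $W$ is an irreducible algebraic representation and $\pi$ is parabolically induced from a compactly induced supercuspidal representation. It says that the cohomology of the dual of $V$ is finite-dimensional and splits into a cuspidal and an Eisenstein summand, and it describes the first of these. Theorem 1.2 of \cite{Tar} extends the finiteness to all $\pi$ of finite length when the local groups at $S$ are general linear groups.

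Let $K\subseteq G$ be a maximal compact subgroup and $\g$ the complexified Lie algebra of $G$. A \emph{Casselman--Wallach representation} of $G$ is a smooth Fr\'echet representation $W$ of moderate growth whose module $W_K$ of $K$-finite vectors has finite length. Examples are the finite-dimensional representations, the smooth principal series, and the smooth vectors in any irreducible unitary representation. Let $\Acal$ be the space of all automorphic forms on $\Gbf(F)\backslash\Gbf(\A_F)$, with no central character imposed.

\begin{theorem}\label{thm:main}
Let $W$ be a Casselman--Wallach representation of $G$ with continuous dual $W'$, and let $\pi$ be a finitely generated smooth representation of $G_S$. Put $V=W\otimes\pi$ and $V'=\Hom_\C(\pi,W')$. Then $H_*(K^S,V)$ is finite-dimensional, and for all $n$ there are Hecke-equivariant isomorphisms
\[
 H_n(K^S,V)^*\simeq H^n(K^S,V')\simeq
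 \Ext^n_{(\g,K)\times G_S}\bigl(W_K\otimes\pi,\Acal^{K^S}\bigr).
\]
\end{theorem}

The choice of smooth vectors matters. With analytic vectors, $H^0$ consists of forms with no growth condition \cite{KS}. For $\SL_2(\Z)$ and the discrete series of weight $12$ it contains $\Delta j^n$ for all $n\ge0$, so finiteness fails.

\subsection{The cuspidal and Eisenstein summands}\label{ss:theta}

Let $\chi$ be a conjugacy class of pairs $(\mathbf L,\sigma)$, where $\mathbf L$ is a Levi subgroup of $\Gbf$ and $\sigma$ is a cuspidal representation of $\mathbf L(\A_F)$, not necessarily unitary. Let $\mathfrak W_\sigma$ be the stabiliser of $\sigma$ in $N_{\Gbf(F)}(\mathbf L)/\mathbf L(F)$.

For a parabolic subgroup $P$ with Levi factor $\mathbf L$ and $s\in X^*_F(\mathbf L)\otimes\C$, take the $\sigma$-isotypic cusp forms, twist them by $s$, and form the normalised induction. Let $I_P(s)$ be its space of smooth, $K$-finite, $K^S$-fixed vectors. Let $\Ical_P$ be the space of germs at $s=0$ of holomorphic sections of the contragredient family. Fix one such parabolic $P_0$, and let $M_{P|P_0}(w,s)\colon I_{P_0}(s)\to I_P(ws)$ be the global intertwining operators. We define a space of germs of meromorphic sections by
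\begin{equation}\label{eq:theta}
 \Theta_\chi=\Bigl\{\ \sum_P\sum_{w\in\mathfrak W_\sigma}{}^tM_{P|P_0}(w,s)\,h_P(ws)\ :\ h_P\in\Ical_P\Bigr\}.
\end{equation}
It is a $(\g,K)\times G_S$-module with an action of the Hecke operators away from $S$. Write $G=G^1\times A$ in the usual way, where $A$ is the identity component of the real points of the maximal $\Q$-split central torus of $\operatorname{Res}_{F/\Q}\Gbf$.

\begin{theorem}\label{thm:summands}
In the situation of Theorem \ref{thm:main} there is a Hecke-equivariant decomposition, with finitely many non-zero terms,
\[
 H_n(K^S,V)\simeq\bigoplus_\chi\Tor_n^{(\g,K)\times G_S}(\Theta_\chi,W_K\otimes\pi).
\]
If $A$ acts on $W$ by a character, the dual of the sum of the terms with $\mathbf L=\Gbf$ is
\[
 \bigoplus_\Pi\ \bigoplus_{i+j=n}\C^{m(\Pi)}\otimes(\Pi^{S\infty})^{K^S}\otimes
 \Ext^i_{\g^1,K}(W_K,\Pi_\infty)\otimes\Ext^j_{G_S}(\pi,\Pi_S).
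\]
Here $\Pi$ runs over the cuspidal representations on which $A$ acts by that character, and $m(\Pi)$ is the cuspidal multiplicity.
\end{theorem}

For the coefficients of \cite{Tar}, second adjunction turns the last factor into an $\Ext$ group of the Jacquet module of $\Pi_S$, and one recovers his description. The terms with $\mathbf L\ne\Gbf$ form the Eisenstein summand. For $\GL_n(\Z)$ and regular spherical principal series we express their dimensions through the zeros and poles of Rankin--Selberg $L$-functions (Theorem \ref{thm:gln}). The first case in which zeros matter is the following.

\begin{theorem}\label{thm:zeta}
Let $|\re u|<\frac12$, and let $W$ be the smooth normalised principal series $|\cdot|^{1/2}\times|\cdot|^{u}\times|\cdot|^{-1/2}$ of $\GL_3(\R)$. Then
\[
 \sum_i\dim H_i(\GL_3(\Z),W)\,t^i=
 \begin{cases}1&\text{if }\zeta(\frac12+u)\ne0,\\ 2+t&\text{if }\zeta(\frac12+u)=0.\end{cases}
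\]
\end{theorem}

\subsection{Relation to previous work}

For finite-dimensional $W$ and trivial $\pi$, the cohomology was computed in \cite{BW,BFG}. For finite-dimensional $W$ and general $\pi$, Theorem \ref{thm:main} follows readily from the theorems of Franke \cite{Fr} and Bernstein \cite{Ber}. Moreover, a recent preprint of Nie \cite{Nie} shows that Tarrach's compact induction hypothesis always holds. The substance of Theorem \ref{thm:main} is therefore the case of infinite-dimensional $W$.

In that case the closest earlier results are due to Bunke--Olbrich. They proved finiteness for cocompact lattices \cite{BO1} and for lattices in groups of real rank one \cite{BO2}. The plan of passing through functions of moderate growth is theirs. Bruggeman--Lewis--Zagier \cite{BLZ} studied Fuchsian groups in detail, and Deitmar--Hilgert \cite{DH} computed a cuspidal part in higher rank. We know of no earlier proof of finiteness in all degrees for non-uniform lattices of higher rank, even when $S$ is empty. A derived theory of globalisations based on $D$-modules was announced by Kashiwara--Schmid \cite{KS}; our proofs do not use it.

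The duality between $\Theta_\chi$ and automorphic forms is a reformulation of Franke's theorem on Laurent coefficients of Eisenstein series. The local algebra behind Theorem \ref{thm:zeta} is closely related to that of Kapranov--Schiffmann--Vasserot \cite{KSV}, where zeros of $\zeta$ give cubic relations in a Hall algebra. We make no claim about the locally analytic coefficients also considered in \cite{Tar}.

\subsection{Methods}

For an arithmetic group $\Gamma$, we first identify $H_*(\Gamma,W)$ with the $(\g,K)$-homology of $\Scal(\Gamma\backslash G)\cotimes W$, where $\Scal$ denotes the Schwartz space. Franke's work controls $\Scal(\Gamma\backslash G)$ one $K$-type at a time. This is enough if $W$ is finite-dimensional. In general, one has to solve infinitely many overdetermined systems on $\Gamma\backslash G$ with bounds polynomial in the $K$-type. The key technical result says that such bounds are automatic.

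\begin{theorem}\label{thm:key}
Let $u\colon E_1\to E$ be a morphism of smooth Fr\'echet representations of $G$ of moderate growth. Suppose that the image of $u$ contains the $K$-finite vectors of $E$, and contains $\mathcal JE$ for some ideal $\mathcal J$ of finite codimension in the centre of $U(\g)$. Then $u$ is surjective.
\end{theorem}

When $E_1$ and $E$ have finite length, this is the Casselman--Wallach theorem \cite{Cas1,Wal,BK}. Our proof does not use that theorem. Modulo $\mathcal J$, a vector is microlocally supported on the nilpotent cone, and each small piece of that cone is contracted by some element of $G$. A vector of high frequency is therefore a sum of translates of vectors of half that frequency, and we iterate. Reaching high $K$-types by translating low ones is also the idea of Bernstein--Kr\"otz \cite{BK}. The microlocal view of representations is that of \cite{NV}, and the iteration follows the Lasota--Yorke argument for transfer operators (cf.\ \cite{Hen}).

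\subsection{Organisation of the article}

Section \ref{s:key} proves Theorem \ref{thm:key}. Section \ref{s:comparison} uses it to compare algebraic and completed tensor products in homology. Section \ref{s:global} contains the global part of the proof of Theorem \ref{thm:main}. Theorems \ref{thm:summands} and \ref{thm:zeta} are proved in Section \ref{s:eis}.

\subsection{Notation}

We write $\g_0,\kk_0$ for the real Lie algebras, $Z$ for the centre of $U(\g)$, and $z\mapsto\check z$ for its antipode. We fix a bi-$K$-invariant submultiplicative algebraic norm $\|g\|\ge1$ on $G$. An \emph{SF-representation} is a smooth Fr\'echet representation of moderate growth. The Schwartz algebra $\Scal(G)$ acts on it continuously; see \cite{BK}. Casselman--Wallach representations are nuclear. Completed tensor products are projective, and a star denotes the algebraic dual.

Let $\Ecal$ be the convolution algebra of compactly supported distributions on $G$. It contains $G$, $U(\g)$ and the idempotent $e_\tau$ of each $K$-type $\tau$, and $Z$ is central in it. Convolution is written by juxtaposition.

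Choose homogeneous polynomial generators of $S(\g)^\g$, each lying in $\operatorname{Lie}A$ or in $S(\g^1)$, and let $c_1,\dots,c_l\in Z$ be their symmetrisations. A \emph{system} is a tuple $z=(p_1(c_1),\dots,p_l(c_l))$ with non-constant polynomials $p_i$. The ideal $(z)$ has finite codimension, every ideal of finite codimension contains a system, and $\check z$ is again a system. We write $\Kos(z,N)$ for the Koszul complex of $z$ on a module or complex $N$.

\section{A surjectivity criterion}\label{s:key}

Fix a system $z$. Give $\g_0$ the inner product defined by an invariant form and the Cartan involution. Let $(X_i)$ be an orthonormal basis of $\g_0$ extending one of $\kk_0$. For $k\ge1$, let $e_k$ be the sum of the finitely many $e_\tau$ for which $-\sum_{X_i\in\kk_0}X_i^2$ acts on $\tau$ by a scalar at most $k^2$.

\subsection{Reduction to finitely many \texorpdfstring{$K$}{K}-types}

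\begin{lemma}\label{lem:parametrix}
For each $K$-type $\tau$ there are $y\in(z)$, $\phi\in C_c^\infty(G)$ and $b\in\Ecal$, with $\phi$ and $b$ commuting with $K$, such that $e_\tau=(\phi+yb)e_\tau$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the Casimir element and $\Delta=\sum X_i^2$. Choose a non-constant polynomial $p$ with $y=p(\Omega)\in(z)$. There is a constant $c$ such that $ye_\tau=p(\Delta+c)e_\tau$. The operator $p(\Delta+c)$ is elliptic. Cutting off a local fundamental solution gives $p(\Delta+c)b=1-\phi$. Now average $b$ and $\phi$ under conjugation by $K$.
\end{proof}

By Harish-Chandra's finiteness theorem, only finitely many irreducible $(\g,K)$-modules are killed by $z$. Fix $e=e_{k_0}$ which kills none of them.

\begin{lemma}\label{lem:types}
Every $e_k$ is a finite sum of elements $\phi eh$ and $z_ih$, with $\phi\in C_c^\infty(G)$ and $h\in\Ecal$.
\end{lemma}

\begin{proof}
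Let $\Hcal\subseteq\Ecal$ be the algebra of bi-$K$-finite distributions supported on $K$. The quotient of $\Hcal e_k$ by $\Hcal e\Hcal e_k+(z)\Hcal e_k$ is a finitely generated $(\g,K)$-module killed by $e$ and $z$. It has no irreducible quotient, so it is zero. Thus $e_k\in\Hcal e\Hcal+(z)\Hcal$. By Lemma \ref{lem:parametrix}, $\Hcal e\subseteq C_c^\infty(G)e+(z)\Ecal$.
\end{proof}

\subsection{A contraction estimate}

For $f\in\Scal(G)$ and integers $r,N\ge0$ put
\[
 |f|_{r,N}^2=\sum_{i_1,\dots,i_r}\int_G|(X_{i_1}\cdots X_{i_r}f)(x)|^2\,\|x\|^{2N}dx,
 \qquad \|f\|_{r,N}^2=\sum_{r'\le r}|f|_{r',N}^2 .
\]
The norms $\|\cdot\|_{r,N}$ define the topology of $\Scal(G)$. Given $r,N$ and $h\in\Ecal$, there are $M=M(r,N)$, $r'$ and $C$ such that
\begin{equation}\label{eq:moderate}
 \|gf\|_{r,N}\le C\|g\|^M\|f\|_{r,N}\quad(g\in G),\qquad \|hf\|_{r,N}\le C\|f\|_{r',N}.
\end{equation}
Note that $N$ does not change. These norms are $K$-invariant Hilbert norms, so
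\begin{equation}\label{eq:gain}
 \|(1-e_k)f\|_{r,N}\le\|f\|_{r,N},\qquad \|(1-e_k)f\|_{r-1,N}\le k^{-1}\|f\|_{r,N}.
\end{equation}

\begin{lemma}\label{lem:contract}
There are $g_0,\dots,g_m\in G$ and $t_j,b_i\in\Ecal$ with $1=\sum_jg_jt_j+\sum_iz_ib_i$ and
\[
 \|t_jf\|_{r,N}\le C_N2^{-r}\|f\|_{r,N}+C_{r,N}\|f\|_{r-1,N}\qquad(r\ge1,\ N\ge0),
\]
where $C_N$ does not depend on $r$.
\end{lemma}

\begin{proof}
Trivialise $T^*G$ right-invariantly, so that left convolution by $X\in\g_0$ has symbol $\sqrt{-1}\,\xi(X)$. The common zero set in $\g_0^*$ of the principal symbols $\sigma_i$ of the $z_i$ is the nilpotent cone. By the Jacobson--Morozov theorem, for each nilpotent $\xi\ne0$ there is $g\in G$ with $|\xi\circ\Ad g|<|\xi|/2$.

A partition of unity on the unit sphere now gives $g_1,\dots,g_m\in G$ and smooth functions $\alpha_j,\beta_i$ on $\g_0^*\smallsetminus\{0\}$, homogeneous of degrees $0$ and $-\deg z_i$, such that
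\[
 1=\sum_j\alpha_j+\sum_i\sigma_i\beta_i,\qquad 0\le\alpha_j\le1,\qquad
 |\xi\circ\Ad g_j|\le|\xi|/2\ \text{ on the support of }\alpha_j .
\]
Smooth these functions near $\xi=0$ and take inverse Fourier transforms. Cut the results off outside a small neighbourhood of $0\in\g_0$ and transport them by the exponential map. We obtain $a_j,b_i\in\Ecal$ which act by left convolution as classical pseudodifferential operators with principal symbols $\alpha_j,\beta_i$. Set
\[
 t_j=g_j^{-1}a_j\quad(j\ge1),\qquad g_0=1,\qquad t_0=1-\sum_ja_j-\sum_iz_ib_i .
\]
The required identity holds, and $t_0$ has order $-1$.

First let $f$ be supported in a fixed compact neighbourhood $B$ of $1$. We have $Xg_j^{-1}=g_j^{-1}\Ad(g_j)X$, and translations are unitary on $L^2(G)$. So for $j\ge1$ we have $|t_jf|_{r,0}^2=\langle Df,f\rangle$, where $D$ is a pseudodifferential operator of order $2r$ with principal symbol
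\[
 \alpha_j(\xi)^2\,|\xi\circ\Ad g_j|^{2r}\le4^{-r}|\xi|^{2r}.
\]
For $j=0$ the same holds with principal symbol $0$. G\aa rding's inequality gives
\begin{equation}\label{eq:garding}
 |t_jf|_{r,0}^2\le2\cdot4^{-r}|f|_{r,0}^2+C_r\|f\|_{r-1,0}^2\qquad(r\ge1).
\end{equation}
Also $|t_jf|_{0,0}\le C|f|_{0,0}$. By right invariance, the same estimates hold for $f$ supported in any $By$.

For general $f$, choose a smooth $\psi$ of integral $1$ supported in $B$, and put $f_y(x)=\psi(xy^{-1})f(x)$. Then $f=\int f_y\,dy$, and $t_jf_y$ is supported in $B'y$ for a fixed compact set $B'$. The Cauchy--Schwarz inequality and the Leibniz rule give
\begin{align*}
 |t_jf|_{r,N}^2&\le C_N\int\|y\|^{2N}|t_jf_y|_{r,0}^2\,dy,\\
 \int\|y\|^{2N}|f_y|_{r,0}^2\,dy&\le C_N|f|_{r,N}^2+C_{r,N}\|f\|_{r-1,N}^2 ,
\end{align*}
where the last term is absent for $r=0$. The constants $C_N$ involve only $N$, $B'$ and $\sup|\psi|$. Together with \eqref{eq:garding}, this bounds $|t_jf|_{r,N}$ as required. The same estimates bound $|t_jf|_{r',N}$, for $r'<r$, by a multiple of $\|f\|_{r-1,N}$.
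\end{proof}

Given $k$, put $s_j=t_j(1-e_k)$ and $\ell_k=e_k+\sum_iz_ib_i(1-e_k)$. Then $1=\ell_k+\sum_jg_js_j$. For a word $w=(j_1,\dots,j_n)$ in $\{0,\dots,m\}$ put $g_w=g_{j_1}\cdots g_{j_n}$ and $s_w=s_{j_n}\cdots s_{j_1}$. Iteration gives
\begin{equation}\label{eq:words}
 1=\sum_{|w|<n}g_w\ell_ks_w+\sum_{|w|=n}g_ws_w .
\end{equation}

\begin{lemma}\label{lem:words}
Given $\theta>0$ and $N$, there are $r_1,k_1$ with the following property. For all $k\ge k_1$ and all $r\ge r_1$ there is $C$ such that $\|s_wf\|_{r,N}\le C\theta^{|w|}\|f\|_{r,N}$ for all $w$ and $f$.
\end{lemma}

\begin{proof}
Choose $r_1$ with $C_N2^{-r_1}\le\theta/4$, and then $k_1\ge4C_{r_1,N}/\theta$. By Lemma \ref{lem:contract} and \eqref{eq:gain}, each $s_j$ has operator norm at most $\theta/2$ for $\|\cdot\|_{r_1,N}$. Let $u_r(n)$ be the largest operator norm for $\|\cdot\|_{r,N}$ of an $s_w$ with $|w|=n$. For $r>r_1$ we have
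\[
 u_r(n+1)\le\tfrac\theta2\,u_r(n)+C_{r,N}\,u_{r-1}(n).
\]
Hence $u_r(n)=O(\theta^n)$ by induction on $r$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proposition}\label{prop:ideal}
The following map is surjective:
\[
 \Scal(G)^l\oplus\bigl(\Scal(G)\cotimes\Scal(G)\bigr)\longrightarrow\Scal(G),\qquad
 ((f_i),f\otimes f')\longmapsto\sum_iz_if_i+fef' .
\]
\end{proposition}

\begin{proof}
A continuous linear map of Fr\'echet spaces is surjective if the preimage of every equicontinuous set under its transpose is equicontinuous \cite[26.1]{MV}. So fix $r_0$ and $N$, and let $\Lambda$ be the set of $T\in\Scal(G)'$ satisfying
\[
 |T(z_if)|\le\|f\|_{r_0,N},\qquad |T(fef')|\le\|f\|_{r_0,N}\|f'\|_{r_0,N}
\]
for all $i,f,f'$. We must show that $\Lambda$ is equicontinuous.

Put $M=M(r_0,N)$. By Lemma \ref{lem:types}, \eqref{eq:moderate} and the centrality of the $z_i$, for each $k$ there are $C_k$ and $r(k)$ such that
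\begin{equation}\label{eq:low}
 |T(g\ell_kf)|\le C_k\|g\|^M\|f\|_{r(k),N}\qquad(T\in\Lambda,\ g\in G).
\end{equation}
The exponents $M$ and $N$ do not depend on $k$.

Say that $T$ has \emph{type} $(M',N')$ if $|T(gf)|\le C\|g\|^{M'}\|f\|_{r,N'}$ for some $C$ and $r$. By \eqref{eq:moderate}, every $T$ has some type with $M'\ge M$ and $N'\ge N$. Given such a pair, put
\[
 \theta^{-1}=2(m+1)\max_j\|g_j\|^{M'} .
\]
Choose $k$ to which Lemma \ref{lem:words} applies for both $(\theta,N)$ and $(\theta,N')$.

Let $T\in\Lambda$ have type $(M',N')$, and expand $T(gf)$ by inserting \eqref{eq:words} between $g$ and $f$. There are $(m+1)^n$ words of length $n$. The second sum therefore contributes $O(2^{-n})$, whatever the order $r$ of $T$ may be. By \eqref{eq:low}, the first sum is dominated by a geometric series. Letting $n\to\infty$, we get
\begin{equation}\label{eq:uniform}
 |T(gf)|\le C'\|g\|^M\|f\|_{r',N},
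\end{equation}
where $C'$ and $r'$ depend on $(M',N')$ but not otherwise on $T$.

In particular, every $T\in\Lambda$ has type $(M,N)$. We may therefore apply \eqref{eq:uniform} with $(M',N')=(M,N)$ to all of $\Lambda$. Taking $g=1$ proves equicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Choose a system $z$ in $\mathcal J$. The action map $\Scal(G)\cotimes E=\Scal(G,E)\to E$ is surjective, since $v$ is the image of $g\mapsto\psi(g)g^{-1}v$. Completed projective tensor products preserve surjections of Fr\'echet spaces. Tensoring Proposition \ref{prop:ideal} with $E$, we see that $E$ is the sum of $(z)E$ and the image of $\Scal(G)\cotimes eE$. By hypothesis $eE_1\to eE$ is surjective, hence so is $\Scal(G)\cotimes eE_1\to\Scal(G)\cotimes eE$. Both summands thus lie in the image of $u$.
\end{proof}

\section{Algebraic and completed tensor products}\label{s:comparison}

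Write $C_\bullet(N)=(\bigwedge^\bullet(\g/\kk)\otimes N)^K$ for the complex computing $(\g,K)$-homology. For an SF-representation $E$ and a Casselman--Wallach representation $W$, put
\[
 D(E,W)=\operatorname{Cone}\bigl(C_\bullet(E\otimes W_K)\longrightarrow C_\bullet(E\cotimes W)\bigr).
\]
This complex lies in a fixed bounded range of degrees. It is exact in each variable, because $W$ is nuclear.

We use two standard facts. The first is Wigner's lemma: for $y\in Z$, the operators $y\otimes1$ and $1\otimes\check y$ agree on the homology of both complexes. This holds for any $\g\times\g$-module $N$ with a compatible action of the diagonal $K$. Indeed, it is clear in degree zero, and one shifts dimension using the acyclic module $U(\g\times\g)\otimes_{U(\kk)}N_K$. The second fact is a form of Nakayama's lemma.

\begin{lemma}\label{lem:nakayama}
Let $D$ be a bounded complex of $Z$-modules whose homology is killed by a power of $(z)$. If $\Kos(z,D)$ is acyclic, so is $D$.
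\end{lemma}

\begin{proof}
If $H$ is the lowest non-zero homology group of $D$, then $H/(z)H\ne0$ is a homology group of $\Kos(z,D)$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
If $E$ and $W$ are Casselman--Wallach representations, then $D(E,W)$ is acyclic.
\end{lemma}

\begin{proof}
Let $Q$ be a minimal parabolic subgroup of $G$, with complexified Lie algebra $\mathfrak q$ and nilradical $\mathfrak n$. Casselman's comparison theorem \cite{HT,LLY} says that $E_K\to E$ induces an isomorphism on $\mathfrak n$-homology, or equivalently on $\mathfrak n$-cohomology.

Suppose first that $W$ is induced from a finite-dimensional representation $\rho$ of $Q$. Poincar\'e duality and Frobenius reciprocity identify the map defining $D(E,W)$, up to reindexing, with
\[
 C^\bullet(\mathfrak q,K\cap Q;E_K\otimes\rho')\longrightarrow C^\bullet(\mathfrak q,K\cap Q;E\otimes\rho'),
\]
where $\rho'$ is a twist of $\rho$. After filtering $\rho'$, we may assume that $\mathfrak n$ acts trivially on it. The Hochschild--Serre spectral sequence then shows that the map is a quasi-isomorphism.

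In general, Casselman's subrepresentation theorem and the Casselman--Wallach theorem give an exact sequence $0\to W\to I\to W_1\to0$ of Casselman--Wallach representations, with $I$ induced as above. So $H_q(D(E,W))\simeq H_{q+1}(D(E,W_1))$. Repeating this, we leave the range of degrees in which $D$ lives.
\end{proof}

\begin{proposition}\label{prop:comparison}
Let $E$ be an SF-representation and $z$ a system. Assume that $\Kos(z,e_\tau E)$ has finite-dimensional homology for every $K$-type $\tau$.
\begin{enumerate}
\item The differentials of $\Kos(z,E)$ have closed image, and its homology groups are Casselman--Wallach representations.
\item If $W$ is a Casselman--Wallach representation killed by $\check z$, then $D(E,W)$ is acyclic.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the space of boundaries in degree $q$, and $\overline B$ its closure. The space $e_\tau B$ is the image of a Fr\'echet space and has finite codimension in the $\tau$-isotypic cycles. It is therefore closed, and $e_\tau\overline B=e_\tau B$. Also $(z)\overline B\subseteq B$, because $z$ kills Koszul homology. Theorem \ref{thm:key}, applied to $\Kos_{q+1}(z,E)\to\overline B$, gives $B=\overline B$. The homology groups are thus admissible SF-representations killed by $z$. Such representations have finite length, which proves (1).

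By (1), Lemma \ref{lem:diagonal} and the exactness of $D$, the complex $\Kos(z,D(E,W))=D(\Kos(z,E),W)$ is acyclic. By Wigner's lemma, $(z)^2$ kills the homology of $D(E,W)$. Now apply Lemma \ref{lem:nakayama}.
\end{proof}

\section{\texorpdfstring{$S$}{S}-arithmetic (co)homology}\label{s:global}

Theorem \ref{thm:main} for an open normal subgroup of $K^S$ implies it for $K^S$, by taking invariants. We therefore assume that $K^S$ is neat. In the first two subsections we fix a compact open subgroup $K_S\subseteq G_S$ and put
\[
 Y=\Gbf(F)\backslash\Gbf(\A_F)/K^SK_S .
\]
This is a finite union of quotients $\Gamma\backslash G$ with $\Gamma$ torsion-free and arithmetic. Put $\|\Gamma g\|=\inf_\gamma\|\gamma g\|$. The Schwartz space $\Scal(Y)$ consists of the smooth functions all of whose $U(\g)$-derivatives are $O(\|y\|^{-N})$ for every $N$. It is a nuclear SF-representation \cite{Cas2}, and $\Scal(Y)\cotimes W$ is the space of $W$-valued Schwartz functions.

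\subsection{Rapidly decreasing chains}

The next result is well known for finite-dimensional $W$ (cf.\ \cite{Cas2}). We check that only moderate growth is needed.

\begin{proposition}\label{prop:BS}
The inclusion $C_\bullet(C_c^\infty(Y,W))\to C_\bullet(\Scal(Y)\cotimes W)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
We work on one component $\Gamma\backslash G$. Replace a function $f$ by $g\mapsto gf(g)$. This identifies $q$-chains with forms of codegree $q$ on $X=\Gamma\backslash G/K$, with values in the local system $\mathcal W$ defined by $W$ and the orientation character.

Write $X=X^1\times A$. Compactify $X^1$ as in \cite{BS}, and compactify $A\simeq(0,\infty)^a$, via rational characters, to $[0,\infty]^a$. We get a compact manifold with corners $\overline X$ and an open embedding $j\colon X\to\overline X$. It is covered by finitely many charts of the form
\[
 (x,t)\longmapsto g(x,t)K,\qquad g(x,t)=s(x)a(t),\qquad t\in(0,c)^r .
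\]
Here $x$ lies in a relatively compact coordinate domain, and $s$ is smooth up to its boundary. The element $a(t)$ lies in the split component of a rational parabolic subgroup, and the $t_i$ are inverses of simple roots or are rational characters of $\Gbf$. The boundary is given by $t_1\cdots t_r=0$.

These charts lie in Siegel sets. Hence, up to constants, $\|\Gamma g(x,t)\|$, $\|g(x,t)\|$ and $(t_1\cdots t_r)^{-1}$ are bounded by powers of one another \cite[I.2.2]{MW}. On the preimage of the chart in $G$, the invariant frame and the coordinate frame are related by matrices whose entries are Laurent polynomials in $t$ with smooth coefficients. Since $W$ is smooth of moderate growth, the operators $g(x,t)^{\pm1}$ on $W$ and their derivatives are bounded by powers of $(t_1\cdots t_r)^{-1}$, each seminorm in terms of another one. It follows that the Schwartz chains are exactly the smooth $\mathcal W$-valued forms on $\overline X$ which vanish to infinite order on the boundary.

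These forms are the global sections of a fine resolution of $j_!\mathcal W$. At an interior point this is the Poincar\'e lemma. At a point with $t_i=0$, integration in $t_i$ from $0$ contracts the stalk. The compactly supported forms on $X$ are also the global sections of a fine resolution of $j_!\mathcal W$, and the proposition follows.
\end{proof}

\subsection{Relation to automorphic forms}

Let $\Ucal(Y)$ be the space of $K$-finite smooth functions of uniform moderate growth, and $\Acal(Y)$ its subspace of $Z$-finite vectors. We use the following theorem of Franke \cite[Theorem 16]{Fr}, after passing to the limit over all weights. For every ideal $\mathcal J$ of finite codimension in the centre $Z^1$ of $U(\g^1)$,
\begin{equation}\label{eq:franke}
 \varinjlim_n\Ext^i_{Z^1}\bigl(Z^1/\mathcal J^n,\Ucal(Y/A)\bigr)=0\qquad(i>0).
\end{equation}
We also use Harish-Chandra's theorem that the automorphic forms on $Y$ of a given $K$-type killed by a given system form a finite-dimensional space. It implies that the $(z)$-power torsion of $e_\tau\Acal(Y)$ is an Artinian $Z$-module, for every system $z$.

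\begin{proposition}\label{prop:franke}
Put $E=\Scal(Y)$.
\begin{enumerate}
\item For every system $z$ and $K$-type $\tau$, the homology of $\Kos(z,e_\tau E)$ is finite-dimensional.
\item Integration over $Y$ induces isomorphisms of finite-dimensional spaces
\[
 \Ext^n_{\g,K}(W_K,\Acal(Y))\simeq H_n\bigl(C_\bullet(E\otimes W_K)\bigr)^* .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that the inclusions $e_\tau\Acal(Y)\subseteq e_\tau\Ucal(Y)\subseteq e_\tau E'$ induce quasi-isomorphisms on $\Kos(\check z,-)$.

Consider the first inclusion. A member of $\check z$ coming from $\operatorname{Lie}A$ is an ordinary differential operator with constant coefficients in one logarithmic coordinate on $A$. It is surjective on both spaces, by integration, and its kernel consists of exponential polynomials in that coordinate. Treating the coordinates in turn, we reduce to $Y/A$ and $Z^1$. There \eqref{eq:franke} says that the derived $(\check z)$-power torsion of $\Ucal$ is the $(\check z)$-power torsion of $\Acal$. A Koszul complex depends only on the derived torsion, so the claim follows.

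For the second inclusion, note that $C_c^\infty(G)$ maps $E'$ to functions of uniform moderate growth. By Lemma \ref{lem:parametrix}, some $y\in(\check z)$ is then invertible on $e_\tau E'/e_\tau\Ucal(Y)$. The Koszul complex of this quotient is therefore acyclic.

The homology of $\Kos(\check z,e_\tau\Acal(Y))$ is Artinian and killed by $\check z$, so it is finite-dimensional. Thus, for every $\tau$, the continuous dual of $\Kos(z,e_\tau E)$ has finite-dimensional cohomology. By the open mapping theorem for duals of nuclear Fr\'echet spaces, its differentials have closed image. By the closed range theorem, the same holds for $\Kos(z,e_\tau E)$, and the two homologies are dual. This proves (1).

It also shows that the continuous and algebraic duals of $\Kos(z,e_\tau E)$ have the same cohomology. So, with $E^\sharp=\bigoplus_\tau(e_\tau E)^*$, the complex $\Kos(\check z,E^\sharp/\Acal(Y))$ is acyclic. Choose $z$ such that $\check z$ kills $W$. Wigner's lemma and Lemma \ref{lem:nakayama} give
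\[
 \Ext^*_{\g,K}(W_K,E^\sharp/\Acal(Y))=0 .
\]
The standard complex for $\Ext^*_{\g,K}(W_K,E^\sharp)$ is the algebraic dual of $C_\bullet(E\otimes W_K)$. This gives the isomorphism in (2).

Finally, only the $(\check z)$-power torsion of $\Acal(Y)$ contributes to $\Ext^n_{\g,K}(W_K,\Acal(Y))$. Resolve $W_K$ by modules $U(\g)\otimes_{U(\kk)}\tau$ with $\tau$ finite-dimensional. We see that this $\Ext$ group is Artinian. It is killed by $\check z$, so it is finite-dimensional.
\end{proof}

\subsection{Finiteness and duality}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Subrepresentations of finitely generated smooth representations of $G_S$ are finitely generated \cite{Ber}. Hence $\pi$ has a projective resolution $P_\bullet$ by finite sums of representations $\C[G_S/K_S]$.

Let $\Gbf(F)$ act on $C_\bullet(C_c^\infty(G,W))$ by left translation. The map $f\mapsto\int gf(g)\,dg$ makes this complex a resolution of $W$, by the Poincar\'e lemma with compact supports on $G/K$. Its terms are acyclic for arithmetic groups, because a partition of unity makes them direct summands of induced modules. By Shapiro's lemma, the terms of
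\[
 \C[\Gbf(\A_F^{S,\infty})/K^S]\otimes C_\bullet(C_c^\infty(G,W))\otimes P_\bullet
\]
are acyclic for $\Gbf(F)$. Now let $Y_\infty$ denote the tower of the spaces $Y$ as $K_S$ shrinks, and take function spaces on it to be direct limits. Passing to coinvariants, we find that $H_*(K^S,V)$ is computed by the first of the double complexes
\begin{align*}
 C_\bullet(C_c^\infty(Y_\infty,W))\otimes_{G_S}P_\bullet
 &\longrightarrow C_\bullet(\Scal(Y_\infty)\cotimes W)\otimes_{G_S}P_\bullet\\
 &\longleftarrow C_\bullet(\Scal(Y_\infty)\otimes W_K)\otimes_{G_S}P_\bullet .
\end{align*}
The completion is taken at each finite level. Integration maps the double complex
\begin{equation}\label{eq:double}
 \Hom_{G_S}\Bigl(P_\bullet,\Hom_K\bigl({\textstyle\bigwedge^\bullet}(\g/\kk)\otimes W_K,\Acal^{K^S}\bigr)\Bigr)
\end{equation}
to the algebraic dual of the third. All these maps are Hecke-equivariant.

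For a fixed term $\C[G_S/K_S]$ of $P_\bullet$, the three maps are quasi-isomorphisms. For the first, this is Proposition \ref{prop:BS}. For the second, it follows from Propositions \ref{prop:franke}(1) and \ref{prop:comparison}(2). For the third, it is Proposition \ref{prop:franke}(2). They are therefore quasi-isomorphisms of total complexes.

The complex \eqref{eq:double} computes the $\Ext$ groups of the theorem, and by Proposition \ref{prop:franke}(2) these are finite-dimensional. They vanish in large degrees, because $\pi$ has finite projective dimension.

It remains to compare $V'$ with the algebraic dual $V^*$, whose cohomology is $H_*(K^S,V)^*$. Using $P_\bullet$, we reduce to showing that $H^*(\Gamma,W')\to H^*(\Gamma,W^*)$ is bijective for torsion-free arithmetic $\Gamma$. By \cite{BS}, $H_*(\Gamma,W)$ is computed by a finite complex of finite sums of copies of $W$, with continuous differentials. Its homology is finite-dimensional, so the differentials have closed image. Its continuous and algebraic duals thus have the same cohomology.
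\end{proof}

\section{The Eisenstein summand}\label{s:eis}

\subsection{Decomposition by cuspidal support}

We keep the notation of Section \ref{ss:theta}. There is a decomposition $\Acal=\bigoplus_\chi\Acal_\chi$ by cuspidal support \cite[III.3]{MW}. An element of $\Acal_\chi$ is determined by the $\sigma$-components of its constant terms along the parabolics $P$ with Levi factor $\mathbf L$ \cite[I.3.7]{MW}. Moreover, $\Acal_\chi$ is spanned by the Laurent coefficients at $s=0$ of the Eisenstein series attached to $\chi$; see \cite[Corollary 1, p.~236]{Fr} and \cite[Theorem 1.4]{FS}.

Let $R$ be the ring of germs of holomorphic functions of $s$ at $0$, and put $R_0=R^{\mathfrak W_\sigma}$. Once a $K$-type and a level $K_S$ are fixed, $\Ical_P$ and $\Theta_\chi$ become finitely generated modules over the Noetherian local ring $R_0$. For such a module $N$, let $N^\vee$ be the space of linear forms which kill $\mathfrak m^nN$ for some $n$, where $\mathfrak m$ is the maximal ideal. This functor is exact by the Artin--Rees lemma, and $N$ is finite-dimensional if $N^\vee$ is. We extend it to representations by summing over $K$-types and taking the limit over $K_S$.

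\begin{proposition}\label{prop:theta}
There is a Hecke-equivariant isomorphism $\Acal_\chi^{K^S}\simeq\Theta_\chi^\vee$ of $(\g,K)\times G_S$-modules.
\end{proposition}

\begin{proof}
The space $\Ical_P^\vee$ is spanned by the functionals $h\mapsto\partial\langle f,h(s)\rangle|_{s=0}$, where $f$ is a constant section of $I_P(s)$ and $\partial$ is a differential operator with constant coefficients. Identify this functional with the function $\partial f_s|_{s=0}$ on $\Gbf(\A_F)$. The constant terms then give an injection $c\colon\Acal_\chi^{K^S}\to\bigoplus_P\Ical_P^\vee$.

Choose a product $q$ of linear forms which clears the poles near $0$ of the Eisenstein series $E_{P_0}(f,s)$ and of the intertwining operators; see \cite{BL} for their meromorphic continuation. One $q$ works for all $f$, because $I_{P_0}(0)$ is finitely generated. Define
\[
 \varepsilon\colon\Ical_{P_0}^\vee\longrightarrow\Acal_\chi^{K^S},\qquad
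 \partial f_s|_{s=0}\longmapsto\partial\bigl(q(s)E_{P_0}(f,s)\bigr)\big|_{s=0}.
\]
Multiplying a vector-valued power series by a non-zero scalar power series does not change the span of its coefficients. By the functional equations, the image of $\varepsilon$ therefore contains the Laurent coefficients of all Eisenstein series of level $K^S$ attached to $\chi$. So $\varepsilon$ is surjective.

The part of the constant term of $E_{P_0}(f,s)$ along $P$ which specialises to $\sigma$ is $\sum_{w\in\mathfrak W_\sigma}(M_{P|P_0}(w,s)f)_{ws}$ \cite[II.1.7]{MW}. Let $\vartheta$ be the map on $\bigoplus_P\Ical_P$ whose image is \eqref{eq:theta}. Then $c\circ\varepsilon$ is the transpose of the $R_0$-linear map $q\vartheta\colon\bigoplus_P\Ical_P\to\Ical_{P_0}$. Its image is $(q\Theta_\chi)^\vee\simeq\Theta_\chi^\vee$, by exactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:summands}]
Resolve $W_K\otimes\pi$ by finitely generated projective $(\g,K)\times G_S$-modules $Q_\bullet$. Then $\Hom(Q_\bullet,\Acal^{K^S})$ is the direct sum over $\chi$ of the complexes $\Hom(Q_\bullet,\Acal_\chi^{K^S})$. By Proposition \ref{prop:theta}, the summand for $\chi$ is obtained by applying $(-)^\vee$ to the coinvariants of $\Theta_\chi\otimes Q_\bullet$. These form a complex of finitely generated $R_0$-modules which computes the $\Tor$ groups. The decomposition now follows from Theorem \ref{thm:main}.

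If $\chi=(\Gbf,\Pi)$, then $\Acal_\chi=\C^{m(\Pi)}\otimes\Pi\otimes\C[\operatorname{Lie}A]$. In the Hochschild--Serre spectral sequence for $\operatorname{Lie}A$, the polynomial factor contributes nothing unless the characters of $A$ on $W$ and $\Pi$ agree. If they do, it contributes the constants in degree zero. The K\"unneth formula gives the stated expression.
\end{proof}

\subsection{The case of \texorpdfstring{$\GL_n$}{GLn}}

Take $F=\Q$, $S=\varnothing$ and level $\GL_n(\widehat\Z)$. Let $\lambda\in\C^n$ have distinct entries, with $\re\lambda_1\ge\dots\ge\re\lambda_n$. Let $W_\lambda=|\cdot|^{\lambda_1}\times\dots\times|\cdot|^{\lambda_n}$ be the smooth normalised principal series.

Consider the sets $\chi=\{\rho_1,\dots,\rho_r\}$ of cuspidal representations of general linear groups, spherical at every place, whose archimedean parameters together make up $\lambda$. For such a $\chi$, let $\mathfrak I_\chi$ be the fractional ideal of $R=\C\{s_1,\dots,s_r\}$ generated by the products
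\[
 \prod_{i\prec j}L(s_i-s_j,\rho_i\times\widetilde\rho_j),
\]
where $\prec$ runs over the total orders on $\{1,\dots,r\}$. The $L$-functions are the completed ones.

\begin{theorem}\label{thm:gln}
With $\chi$ running over these sets,
\[
 \sum_i\dim H_i(\GL_n(\Z),W_\lambda)\,t^i=\sum_\chi(1+t)^{n-r}\sum_i\dim\Tor_i^R(\mathfrak I_\chi,\C)\,t^i .
\]
\end{theorem}

\begin{proof}
The projective module $U(\g)\otimes_{U(\kk)}\C$ is free over $Z$, and its fibres have the same $K$-multiplicities as $W_\lambda$ \cite{KR}. The spherical vector generates $(W_\lambda)_K$ \cite{Kos}, so the fibre at $\lambda$ is $(W_\lambda)_K$. Hence
\[
 \Ext^i_{\g,K}((W_\lambda)_K,N)=\Ext^i_Z(\C_\lambda,N^K)
\]
for every $(\g,K)$-module $N$. By Theorem \ref{thm:main} and Proposition \ref{prop:theta}, the homology is $\bigoplus_\chi\Tor_*^Z(\Theta_\chi^K,\C_\lambda)$. Here $\chi$ runs over the sets above, and $z\in Z$ acts by multiplication by $z(\lambda+s)$.

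Since $\lambda$ is regular, $\mathfrak W_\sigma$ is trivial and $Z$ provides local coordinates on $\C^n$ at $\lambda$. The ring $R$ is the quotient of the local ring of $\C^n$ by $n-r$ coordinates. This accounts for the factor $(1+t)^{n-r}$.

Put $L_{ij}=L(s_i-s_j,\rho_i\times\widetilde\rho_j)$. Let $P_0$ correspond to the usual order and $P$ to an order $\prec$. By the Gindikin--Karpelevich formula and the functional equation, $M_{P|P_0}(1,s)$ acts on the spherical vector by $\prod_{i<j,\ j\prec i}L_{ij}/L_{ji}$. Multiplying by $\prod_{i<j}L_{ji}$ turns this into $\prod_{j\prec i}L_{ij}$. Thus $\Theta_\chi^K\simeq\mathfrak I_\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
Take $\lambda=(\frac12,u,-\frac12)$. The two parameters of a spherical cusp form of level one on $\GL_2$ have equal real parts, because $\SL_2(\Z)$ has no exceptional eigenvalues. On $\GL_3$ the real parts differ by less than $1$, because the local component is generic and essentially unitary. So the only set in Theorem \ref{thm:gln} is $\chi=\{|\cdot|^{1/2},|\cdot|^u,|\cdot|^{-1/2}\}$.

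Put $x=s_1-s_2$ and $y=s_2-s_3$, and let $m$ be the order of vanishing of $\zeta$ at $\frac12+u$. It is also the order at $\frac12-u$. Up to units of $R$,
\[
 L_{12}=x^m,\qquad L_{23}=y^m,\qquad L_{13}=(x+y)^{-1},\qquad L_{21}=L_{32}=L_{31}=1 .
\]
An order with $1\prec3$ has $1\prec2$ or $2\prec3$. Hence $\mathfrak I_\chi$ is generated by $1$, $x^m/(x+y)$ and $y^m/(x+y)$, and it is isomorphic to the ideal $(x+y,x^m)$. For $m=0$ this is the unit ideal. For $m>0$ it has two minimal generators and one relation.
\end{proof}

\end{document}
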